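\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{teo}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\newtheorem{defi}[lm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\step}[1]{\vskip.2cm\noindent{\bf #1}}

\title[Optimal exponents for nonlinear fractional diffusion]{Optimal H\"older exponents for a nonlinear\\ fractional diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $p\ge 2$ and $0<s<1$, we prove that weak solutions of the parabolic fractional $p$-Laplace equation are locally Lipschitz in time and locally H\"older continuous in space with exponent $\min\{1,sp/(p-2)\}$. Both exponents are optimal. In particular, solutions can fail to be Lipschitz in space if $sp<p-2$, and they can fail to be $C^1$ in space if $sp=p-2$.
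\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
We consider local weak solutions of
\begin{equation}\label{PDE}
\partial_t u+(-\Delta_p)^s u=0,
\end{equation}
where $2\le p<\infty$, $0<s<1$ and
\[
(-\Delta_p)^s u(x)=2\,\mathrm{P.V.}\int_{\R^N}\frac{J_p(u(x)-u(x+z))}{|z|^{N+sp}}\,dz,\qquad J_p(a)=|a|^{p-2}a .
\]
Brasco, Lindgren and Str\"omqvist \cite[Theorem 1.2]{BLS} proved that solutions which are bounded on the whole of $\R^N$ are locally $\delta$-H\"older in space and $\gamma$-H\"older in time, for
\begin{equation}\label{old}
\delta<\min\Big\{1,\frac{sp}{p-1}\Big\}\qquad\mbox{and}\qquad \gamma<\frac{1}{\max\{1,\,sp-p+2\}}.
\end{equation}
The aim of this paper is to find the best exponents. They turn out to be $\gamma=1$ and $\delta=\alpha$, where
\begin{equation}\label{alpha}
\alpha=\alpha(s,p):=\left\{\begin{array}{cl}
\dfrac{sp}{p-2},&\mbox{ if } sp\le p-2,\\[8pt]
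1,&\mbox{ if } sp>p-2.
\end{array}\right.
\end{equation}

\begin{oss}[Scalings]\label{oss:scaling}
If $u$ solves \eqref{PDE}, so does $\mu\,u(\lambda x,\mu^{p-2}\lambda^{sp}t)$ for all $\lambda,\mu>0$. For $p>2$, the choice $\mu=\lambda^{-sp/(p-2)}$ leaves time unchanged. Thus an oscillation of width $r$ and height $r^{sp/(p-2)}$ has a lifetime independent of $r$. This is the origin of \eqref{alpha}.
\end{oss}

\subsection{Background and recent developments}
Local boundedness for \eqref{PDE} was studied in \cite{St}, and H\"older continuity for measurable kernels was proved by Liao \cite{Li}. The closest results to ours concern the range $p>2$, $sp>p-2$, and assume that $u$ is continuous in time with values in the tail space. In this setting, Jesus, Sobral and Urbano \cite{JSU} proved Lipschitz continuity in space. They also obtained Lipschitz continuity in time if $sp<p-1$. For Lipschitz estimates with more general kernels, see Prasad \cite{Pr}. Giovagnoli, Jesus and Silvestre \cite{GJS2} then showed that $\nabla u$ is $\beta$-H\"older for some $\beta>0$. They deduced that $u$ is $C^1$ in time if $sp<p-1+\beta$. For $sp>p-1+\beta$, their exponent in time is $(1+\beta)/(sp-p+2)<1$.

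Two questions were therefore left open: the regularity in space for $sp\le p-2$, where we know of no improvement on \eqref{old}, and the boundedness of $\partial_t u$ in the whole range of parameters. For the local $p$-Laplacian, $\partial_tu$ is bounded by a result of Lee, Lian, Yun and Zhang \cite{LLYZ}, which relies on the Bernstein technique. For the Cauchy problem in $\R^N$, bounds on $\partial_t u$ follow from homogeneity and contraction properties (see \cite{Va}), but this argument is global.

For the stationary equation, the threshold $sp/(p-2)$ appears in \cite{BDLMS} and \cite{BS}. Lipschitz continuity for $sp>p-2$ is due to Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS}, and $C^{1,\beta}$ regularity in the same range is proved in \cite{GJS1}.

\subsection{Main results}
We write $Q_{R,r}(x_0,t_0)=B_R(x_0)\times(t_0-r,t_0]$. Tails and weak solutions are defined in Sections \ref{sec:prel} and \ref{sec:weak}.

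\begin{teo}\label{thm:main}
Let $\Omega\subset\R^N$ be open, $I=(t_0,t_1]$, $p\ge2$ and $0<s<1$. Let $u$ be a local weak solution of \eqref{PDE} in $\Omega\times I$ such that
\begin{equation}\label{hyp}
u\in L^\infty_{\rm loc}(\Omega\times I)\cap L^\infty_{\rm loc}(I;L^{p-1}_{sp}(\R^N)).
\end{equation}
Then $u$ is locally $\alpha$-H\"older in space, with $\alpha$ as in \eqref{alpha}, and locally Lipschitz in time.

More precisely, let $Q_{2R,2R^{sp}}(x_0,T_0)\Subset\Omega\times I$ and set
\[
\mathcal M=1+\|u\|_{L^\infty(Q_{R,R^{sp}}(x_0,T_0))}+\operatorname*{ess\,sup}_{T_0-R^{sp}<t<T_0}\mathrm{Tail}(u(\cdot,t);x_0,R).
\]
There is $C=C(N,s,p)$ such that
\begin{equation}\label{mainest}
|u(x_1,\tau_1)-u(x_2,\tau_2)|\le C\,\mathcal M\Big(\frac{|x_1-x_2|}{R}\Big)^\alpha+C\,\mathcal M^{p-1}\,\frac{|\tau_1-\tau_2|}{R^{sp}}
\end{equation}
for all $(x_1,\tau_1),(x_2,\tau_2)\in Q_{R/4,R^{sp}/4}(x_0,T_0)$.
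\end{teo}

The next result shows that $\alpha$ is optimal. It also shows that the condition $sp>p-2$ in the gradient estimate of \cite{GJS2} cannot be relaxed.

\begin{teo}\label{thm:ex}
Let $N\ge1$ and $sp\le p-2$. There exist $T>0$ and a bounded local weak solution $u$ of \eqref{PDE} in $\R^N\times(0,T]$ such that, for every $0<t\le T$,
\[
|u(x,t)-u(0,t)|\le 2|x|^2\quad\mbox{in }\R^N\qquad\mbox{and}\qquad \limsup_{x,y\to0}\frac{|u(x,t)-u(y,t)|}{|x-y|^{\alpha}}>0 .
\]
Consequently, if $sp<p-2$, then $u(\cdot,t)$ is not $\delta$-H\"older near the origin for any $\delta>\alpha$. If $sp=p-2$, then $u(\cdot,t)$ is not $C^1$ near the origin.
\end{teo}

\begin{oss}[Comment on the time regularity]
Under \eqref{hyp}, Lipschitz cannot be replaced by $C^1$. Indeed, a jump in time of the exterior values can produce a jump of $\partial_tu$, see \cite[Remark 1.3]{BLS}.
\end{oss}

\begin{oss}[Comments on the assumption]
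Condition \eqref{hyp} is the one suggested in \cite[Remark 1.4]{BLS}. It is weaker than the global boundedness used there and than the continuity of the tail used in \cite{JSU,GJS2}. For non-negative solutions it is also necessary. Indeed, suppose that $u\ge0$ has the regularity asserted in Theorem \ref{thm:main}, and test the equation with a fixed cut-off. Since $\alpha>s$, the time derivative and the short-range part of the operator give bounded functions of $t$. Hence so does the long-range part, which controls the tail.
\end{oss}

The loss of regularity in Theorem \ref{thm:ex} is a parabolic effect. In \cite[Section 1]{GJS1}, stationary solutions were expected not to be Lipschitz for $sp<p-2$. The opposite is true.

\begin{prop}\label{prop:stat}
Let $sp<p-2$ and let $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^{p-1}_{sp}(\R^N)$ be a weak solution of $(-\Delta_p)^su=0$ in $\Omega$. Then $u\in C^{1,\beta}_{\rm loc}(\Omega)$ for some $\beta=\beta(s,p)>0$.
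\end{prop}

Together with Theorem \ref{thm:main}, this shows that stationary solutions are locally Lipschitz for all $p\ge2$ and $0<s<1$.

\begin{oss}[What is not proved]
For $sp>p-2$ we do not identify the best H\"older exponent of $\nabla u$. Nor do we decide whether $\partial_tu$ is continuous for all $s$ and $p$ when the tail is continuous in time.
\end{oss}

\subsection{Main ideas of the paper}
In space we double the variables, following Ishii and Lions \cite{IL}. This method was adapted to the fractional $p$-Laplacian in \cite{BT,BS,JSU}. We localize with a multiplicative weight, which allows us to reach the endpoint exponent. For $sp>p-2$ the proof exploits the concavity of the modulus of continuity, as in those papers. For $sp\le p-2$ we look instead for the first scale at which $u$ becomes flatter than its worst difference quotient, and we show that the operator has a definite sign at that scale. This is inspired by the nonlinear maximum principle of Constantin and Vicol \cite{CV}, and it covers the critical case $sp=p-2$.

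In time, the difficult range is $sp\ge p-1$, where the operator is not bounded on Lipschitz functions. Let $v$ be the time derivative of $u$, corrected by the long-range part of the operator. It solves a linear equation whose energy is essentially
\[
\E(\varphi)=\iint_{|x-y|<1}\frac{|u(x)-u(y)|^{p-2}\,|\varphi(x)-\varphi(y)|^2}{|x-y|^{N+sp}}\,dx\,dy .
\]
We bound $v$ by a De Giorgi iteration. Nonlocal iterations of this kind go back to \cite{CCV}, and they were applied to the spatial derivatives of $u$ in \cite{GJS1,GJS2}. The obstacle is that $\E$ degenerates where $u$ is flat, so no Sobolev inequality is available. The main new ingredient is Lemma \ref{lm:FK}, a Faber--Krahn type inequality for $\E$ on the superlevel sets of $v$. It holds because $v$ is itself a fractional $p$-Laplacian of $u$, and so cannot have a narrow peak at a point where $u$ is flat.

Finally, for $sp<p-2$ the linearization at a Lipschitz function has an integrable kernel, and flows with integrable kernels are known to behave like ordinary differential equations (compare \cite{BoS}). For Theorem \ref{thm:ex} we show that the oscillations of $|x|^2\sin(|x|^{1-2/\alpha})$ persist for a positive time, including when $sp=p-2$.

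\subsection{Plan of the paper}
Section \ref{sec:prel} fixes the notation. In Section \ref{sec:weak} we localize the equation and prove two comparison lemmas. Sections \ref{sec:space} and \ref{sec:time} contain the estimates in space and in time, which are combined in Section \ref{sec:main}. Theorem \ref{thm:ex} is proved in Section \ref{sec:ex}, and Proposition \ref{prop:stat} in Appendix \ref{sec:stat}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N,s,p$. We set
\[
Q_R=B_R\times(-R,0],\qquad \delta_z\varphi(x)=\varphi(x+z)-\varphi(x),\qquad \sigma=sp-(p-2)<2 .
\]
For $p=2$ we read $|a|^{p-2}$ as $1$. We will often use the elementary inequalities
\begin{equation}\label{J}
c\,(|a|+|a-b|)^{p-2}\le\frac{J_p(a)-J_p(b)}{a-b}\le C\,(|a|+|a-b|)^{p-2},\qquad a\ne b .
\end{equation}

\subsection{Tail spaces}
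The space $L^{p-1}_{sp}(\R^N)$ consists of the functions for which
\[
\|u\|_{L^{p-1}_{sp}}^{p-1}=\int_{\R^N}\frac{|u|^{p-1}}{1+|x|^{N+sp}}\,dx<\infty .
\]
For such functions we put
\[
\mathrm{Tail}(u;x_0,R)^{p-1}=R^{sp}\int_{\R^N\setminus B_R(x_0)}\frac{|u|^{p-1}}{|x-x_0|^{N+sp}}\,dx .
\]

\subsection{Kernels}
Let $K(z)=2|z|^{-N-sp}$. For an even kernel $0\le\Gamma\le K$ we define
\[
\langle\A_\Gamma u,\psi\rangle=\frac12\iint J_p(\delta_zu)\,\delta_z\psi\;\Gamma(z)\,dz\,dx,\qquad
\A_\Gamma u(x)=\mathrm{P.V.}\int J_p(u(x)-u(x+z))\,\Gamma(z)\,dz .
\]
The two definitions agree when $u$ is $C^2$ or when the second integral converges absolutely and locally uniformly. Note that $\A_K=(-\Delta_p)^s$.

Suppose that $\Gamma$ is supported in $\overline{B_\ell}$. Pairing $z$ with $-z$ and using \eqref{J}, we get for $\varphi\in C^2$
\begin{equation}\label{smooth}
|\A_\Gamma\varphi(x)|\le C\,\|\nabla\varphi\|_{L^\infty(B_\ell(x))}^{p-2}\,\|D^2\varphi\|_{L^\infty(B_\ell(x))}\,\ell^{\,p-sp}.
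\end{equation}
Moreover, the monotonicity of $J_p$ gives
\begin{equation}\label{Tmon}
\langle\A_\Gamma u_1,\psi\rangle\ge\langle\A_\Gamma u_2,\psi\rangle,\qquad\mbox{if }\psi=(u_1-u_2)_+\mbox{ in the $\ell$-neighbourhood of }\operatorname{supp}\psi .
\end{equation}
We will work with the kernels
\[
k(z)=2\big(|z|^{-N-sp}-1\big)_+,\qquad k_\ell(z)=2\big(\max\{|z|,\ell\}^{-N-sp}-1\big)_+,\quad 0<\ell\le\tfrac12 .
\]
They are supported in $\overline{B_1}$, and $k_\ell(z)\ge\max\{|z|,\ell\}^{-N-sp}$ in $B_{1/2}$. For $\ell\le\rho$, the differences $k-k_\rho$ and $k_\ell-k_\rho$ are non-negative and supported in $\overline{B_\rho}$.

\section{Weak formulation}\label{sec:weak}

\subsection{Local weak solutions}
We use the notion of solution of \cite{BLS}.

\begin{defi}
A function $u$ is a \emph{local weak solution} of \eqref{PDE} in $\Omega\times I$ if, for every $[T_0,T_1]\subset I$,
\[
u\in L^p([T_0,T_1];W^{s,p}_{\rm loc}(\Omega))\cap L^{p-1}([T_0,T_1];L^{p-1}_{sp}(\R^N))\cap C([T_0,T_1];L^2_{\rm loc}(\Omega))
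\]
and
\[
\int_\Omega u\,\phi\,dx\,\Big|_{T_0}^{T_1}-\int_{T_0}^{T_1}\!\!\int_\Omega u\,\partial_t\phi\,dx\,dt+\int_{T_0}^{T_1}\langle\A_Ku,\phi\rangle\,dt=0
\]
for all $\phi\in L^p([T_0,T_1];W^{s,p}(\Omega))\cap C^1([T_0,T_1];L^2(\Omega))$ whose spatial support is compactly contained in $\Omega$.
\end{defi}

The only regularity result needed for Theorem \ref{thm:main} is the following consequence of \cite[Theorem 1.1]{Li}: \emph{a local weak solution satisfying \eqref{hyp} is continuous in $\Omega\times I$}.

\subsection{Localization}
We call $u$ a \emph{normalized solution} if it is a local weak solution in $Q_{16}$ with
\[
|u|\le1\ \mbox{ in }Q_{16},\qquad \|u(\cdot,t)\|_{L^{p-1}_{sp}}\le1\ \mbox{ for a.e. }t\in(-16,0].
\]
Such a function is a weak solution of
\begin{equation}\label{loc}
\partial_tu+\A_ku=f\quad\mbox{in }Q_{14},\qquad f(x,t)=-\int J_p(u(x,t)-u(\xi,t))\,(K-k)(\xi-x)\,d\xi .
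\end{equation}
The kernel $K-k=2\min\{1,|z|^{-N-sp}\}$ and its gradient are bounded by $C(1+|z|)^{-N-sp}$. Hence, for a.e. $t$ and all $x,y\in B_{14}$,
\begin{equation}\label{f1}
|f(x,t)|\le C,\qquad |f(x,t)-f(y,t)|\le C\big(|x-y|+|u(x,t)-u(y,t)|\big).
\end{equation}
Since $J_p$ is increasing, we also have
\begin{equation}\label{f2}
f(x,t)-f(y,t)\le C|x-y|\qquad\mbox{if }u(x,t)\ge u(y,t).
\end{equation}
We denote by
\[
b_\ell(x,t)=\A_{k_\ell}u(\cdot,t)(x)
\]
the contribution of the scales between $\ell$ and $1$. This function is continuous in $Q_{14}$. The variable $t$ will be omitted when it is fixed.

\subsection{Two comparison lemmas}
The first lemma compares the values of $b_\ell$ at two points.

\begin{lm}\label{lm:two}
Let $u$ be a normalized solution, $0<\ell\le1/2$ and $0<\theta\le1$. At a fixed time, let $x,y\in B_{14}$ satisfy $r:=|x-y|\le\min\{1,\ell/\theta\}$ and $m:=u(x)-u(y)\ge0$. Then
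\[
b_\ell(x)-b_\ell(y)\ge c\,m\int\big(m+|u(x)-u(\xi)|\big)^{p-2}k_\ell(\xi-y)\,d\xi-C_\theta\,r\int_{B_2(x)}\frac{|u(x)-u(\xi)|^{p-1}}{\max\{|\xi-x|,\ell\}^{N+sp+1}}\,d\xi ,
\]
where $c=c(p)$ and $C_\theta=C(N,s,p,\theta)$.
\end{lm}
\begin{proof}
The left-hand side equals
\[
\int\big[J_p(u(x)-u(\xi))-J_p(u(y)-u(\xi))\big]k_\ell(\xi-y)\,d\xi+\int J_p(u(x)-u(\xi))\big[k_\ell(\xi-x)-k_\ell(\xi-y)\big]d\xi .
\]
For the first integral we use \eqref{J}. For the second, we note that $|\nabla k_\ell(z)|\le C\max\{|z|,\ell\}^{-N-sp-1}$, and that $\max\{|z|,\ell\}$ changes by a factor at most $1+1/\theta$ when $z$ is moved by a distance $r$.
\end{proof}

The second lemma is a viscosity-type inequality for $u(x,t)-u(y,t)$, in the spirit of \cite{KKL,JSU}. We derive it directly from the weak formulation, so that no continuity of the tail is needed.

\begin{lm}\label{lm:double}
Let $u$ be a normalized solution and $0<\ell\le1/2$. Let
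\[
D=\overline{B_{2\ell}(x_0)}\times\overline{B_{2\ell}(y_0)}\times[t_0-\tau,t_0]\subset B_{14}\times B_{14}\times(-14,0],\qquad\tau>0 .
\]
Suppose that $\Phi\in C^2(D)$ is positive and that $u(x,t)-u(y,t)\le\Phi(x,y,t)$ in $D$, with equality at $(x_0,y_0,t_0)$. Then
\[
\partial_t\Phi(x_0,y_0,t_0)+b_\ell(x_0,t_0)-b_\ell(y_0,t_0)\le C|x_0-y_0|+C\,\|\nabla\Phi\|_{L^\infty(D)}^{p-2}\|D^2\Phi\|_{L^\infty(D)}\,\ell^{\,p-sp},
\]
where $\nabla$ and $D^2$ act on $(x,y)$.
\end{lm}
\begin{proof}
By adding to $\Phi$ an arbitrarily small multiple of $|x-x_0|^2+|y-y_0|^2+|t-t_0|^2$, we may assume that the contact point is unique. For $\nu>0$, set
\[
\psi=\big(u(x,t)-u(y,t)-\Phi(x,y,t)+\nu\big)_+\quad\mbox{in }D,
\]
and extend it by zero. Then $\int\psi>0$, and the support of $\psi$ shrinks to $(x_0,y_0,t_0)$ as $\nu\to0$. We take $\nu$ small.

We test \eqref{loc} with $\psi(\cdot,y,\cdot)$ and integrate in $y$. We then test it with $\psi(x,\cdot,\cdot)$, integrate in $x$, and subtract. With $\Gamma=k-k_\ell$, we obtain
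\[
\begin{split}
0\le\frac12\iint\psi(x,y,t_0)^2\,dx\,dy&=\int_D\psi\,\big[f(x,t)-f(y,t)-b_\ell(x,t)+b_\ell(y,t)-\partial_t\Phi\big]\,dx\,dy\,dt\\
&\quad-\iint\langle\A_\Gamma u,\psi(\cdot,y,t)\rangle\,dy\,dt+\iint\langle\A_\Gamma u,\psi(x,\cdot,t)\rangle\,dx\,dt .
\end{split}
\]
To justify this, one first replaces $u$ by its backward Steklov averages, both in the equation and in $\psi$. The resulting test functions converge to $\psi$ uniformly, and weakly in $L^p$ with values in $W^{s,p}$ in each of the two space variables. The averages of $\A_ku$ converge strongly in the dual space, so the identity passes to the limit.

For fixed $(y,t)$ we have $\psi=(u-\varphi)_+$, where $\varphi$ is $\Phi(\cdot,y,t)$ plus a constant. For fixed $(x,t)$ we have $\psi=(\tilde\varphi-u)_+$, where $\tilde\varphi$ is $-\Phi(x,\cdot,t)$ plus a constant. By \eqref{Tmon} and \eqref{smooth}, the last two terms are at most
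\[
C\,\|\nabla\Phi\|_\infty^{p-2}\|D^2\Phi\|_\infty\,\ell^{\,p-sp}\int\psi .
\]
On the support of $\psi$ we have $u(x,t)>u(y,t)$, so \eqref{f2} applies. We divide by $\int\psi$ and let $\nu\to0$.
\end{proof}

\section{Optimal spatial regularity}\label{sec:space}

\begin{prop}\label{prop:space}
Let $u$ be a normalized solution. Then
\[
|u(x,t)-u(y,t)|\le C|x-y|^\alpha\qquad\mbox{for all }(x,t),(y,t)\in Q_{10}.
\]
\end{prop}
\begin{proof}
We divide the proof into four steps.

\step{Step 1: The maximum point.}
Given a point of $Q_{10}$, we take it as the origin of the coordinates. The results of Section \ref{sec:weak} are then available in $Q_4$. For $0\le r\le1$, define
\[
\omega(r)=r^\alpha\quad\mbox{if }\sigma\le0,\qquad\omega(r)=r-\tfrac12r^{1+\kappa}\quad\mbox{if }\sigma>0 .
\]
The exponent $\kappa\in(0,1/4)$ and an integer $n\ge4$ will be chosen in Steps 3 and 4, in terms of $s$ and $p$ only. The function $\omega$ is increasing and concave, and $r/2\le\omega(r)\le r^\alpha$. Let $\zeta(x,t)=(1-|x|^2)_+(1+t)$. For $\varepsilon>0$ we set
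\[
\Lambda=\max\left\{\zeta(x,t)^n\,\frac{u(x,t)-u(y,t)}{\omega(|x-y|)+\varepsilon}\ :\ |x|\le1,\ |x-y|\le1,\ -1\le t\le0\right\}.
\]
It is enough to prove that $\Lambda\le C$ independently of $\varepsilon$, and to apply this to $u$ and $-u$. We assume that $\Lambda$ is large and look for a contradiction.

Let $(x_0,y_0,t_0)$ be a maximum point. From now on $u=u(\cdot,t_0)$, and
\[
d=\zeta(x_0,t_0),\quad r=|x_0-y_0|>0,\quad L=\Lambda d^{-n},\quad m=u(x_0)-u(y_0)=L(\omega(r)+\varepsilon),\quad G=m^{p-1}r^{-sp}.
\]
Since $m\le2$ and $L\ge\Lambda\ge1$, we have
\begin{equation}\label{sizes}
r\le\frac4L,\qquad\frac1d\le L^{1/n}\le Cr^{-1/n},\qquad r\le2m .
\end{equation}
In particular, both $r$ and $r/d\le Cr^{3/4}$ are small when $\Lambda$ is large.

For $|z|\le d/4$ we have $\zeta(x_0+z,t_0)\ge d-2|z|\ge d/2$. The definition of $\Lambda$ then gives
\begin{equation}\label{max1}
u(x_0+z)-u(x_0+z-h)\le L\Big(1+C\frac{|z|}{d}\Big)\big(\omega(|h|)+\varepsilon\big),\qquad|z|\le\frac d4,\ |h|\le1 .
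\end{equation}
By the concavity of $\omega$, it follows that
\begin{equation}\label{max2}
|u(\xi)-u(\xi')|\le C_1m\Big(1+\frac{|\xi-\xi'|}{r}\Big),\qquad\xi,\xi'\in\overline{B_{d/4}(x_0)},
\end{equation}
for some $C_1\ge1$.

\step{Step 2: The basic inequality.}
Let $\theta=r^{1/(2+2sp)}\le1/8$ and $\ell=\theta r$. We apply Lemma \ref{lm:double} with
\[
\Phi=\Lambda\,\zeta(x,t)^{-n}\big(\omega(|x-y|)+\varepsilon\big),\qquad\tau=d/4 .
\]
In $D$ we have $|x-y|\in[r/2,3r/2]$ and $\zeta\ge d/2$. Hence $|\partial_t\Phi|\le Cm/d$, $|\nabla\Phi|\le Cm/r$ and $|D^2\Phi|\le Cm/r^2$. We obtain
\begin{equation}\label{visc}
b_\ell(x_0)-b_\ell(y_0)\le C\,\frac md+C\,G\,\theta^{p-sp}.
\end{equation}
Now let $\rho\in[r,d/8]$, and set
\[
e(z)=m-\big(u(x_0+z)-u(y_0+z)\big).
\]
By \eqref{max1}, $e(z)\ge-Cm|z|/d$ for $|z|\le\rho$. Together with \eqref{J} and \eqref{max2}, this yields
\[
J_p(u(x_0)-u(x_0+z))-J_p(u(y_0)-u(y_0+z))\ge c\,e(z)_+^{p-1}-Cm^{p-1}\Big(1+\frac{|z|}r\Big)^{p-2}\frac{|z|}d .
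\]
We integrate against $k_\ell-k_\rho$. The region $|z|\le r$ contributes at most $CG\,r\theta^{-sp}/d$ to the error term, and $r\theta^{-sp}/d\le r^{1/2}/d\le Cr^{1/4}$. The region $r<|z|<\rho$ contributes at most $CG(r/d)\int_1^{\rho/r}\tau^{-\sigma}d\tau$. Combining this with \eqref{visc}, we get
\begin{equation}\label{basic}
c\int e_+^{p-1}(k_\ell-k_\rho)\,dz+b_\rho(x_0)-b_\rho(y_0)\le C\left(\frac md+G\,r^{\gamma_0}+G\,\frac rd\int_1^{\rho/r}\tau^{-\sigma}\,d\tau\right),
\end{equation}
where $\gamma_0=\min\{1/4,(p-sp)/(2+2sp)\}$.

\step{Step 3: Conclusion for $sp>p-2$.}
Here $\sigma>0$. We choose
\[
\sigma'=\min\{\sigma,\tfrac12\},\qquad n\ge\max\Big\{4,\frac{2(sp+1)}{\sigma'}\Big\},\qquad\gamma=\min\Big\{\gamma_0,\frac{\sigma'}2\Big\},\qquad\kappa=\frac\gamma p,\qquad\rho=\frac d8 .
\]
Lemma \ref{lm:two} and $|u|\le1$ give $b_\rho(x_0)-b_\rho(y_0)\ge-Cr\,d^{-sp-1}$. Since $r\le2m$, we have $m\le CGr^\sigma$. By \eqref{sizes},
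\[
\frac md+\frac r{d^{sp+1}}\le CGr^{\sigma'/2},\qquad\frac rd\int_1^{\rho/r}\tau^{-\sigma}d\tau\le\frac{2r^{\sigma'}}d\le Cr^{\sigma'/2}.
\]
Thus \eqref{basic} becomes
\begin{equation}\label{case2}
\int e_+^{p-1}(k_\ell-k_\rho)\,dz\le CGr^\gamma .
\end{equation}
Let $a=x_0-y_0$ and $|z|<r$. We use \eqref{max1} with $h=2a$, together with the identity $2\omega(r)-\omega(2r)=(2^\kappa-1)r^{1+\kappa}$. For $r$ small, this gives
\[
\begin{split}
e(z)+e(z-a)&=2m-\big(u(x_0+z)-u(x_0+z-2a)\big)\\
&\ge L\big((2^\kappa-1)r^{1+\kappa}+\varepsilon\big)-Cm\frac rd\ge c\,m\,r^\kappa .
\end{split}
\]
Therefore $e\ge c\,m\,r^\kappa$ on a subset of $B_{2r}$ of measure at least $|B_r|/2$. Since $4r\le\rho$, we have $k_\ell-k_\rho\ge c\,r^{-N-sp}$ in $B_{2r}$. The left-hand side of \eqref{case2} is then at least $cGr^{\kappa(p-1)}$. As $\kappa(p-1)<\gamma$, this is impossible for $r$ small.

\step{Step 4: Conclusion for $sp\le p-2$.}
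Here $\sigma\le0$ and $p>2$. We choose $n\ge\max\{4,2/(p-2)\}$. Since $m\ge Lr^\alpha$ and $\alpha(p-2)=sp$, we have $G\ge mL^{p-2}$. Hence
\begin{equation}\label{time}
\frac md\le G\,L^{-(p-2)/2}.
\end{equation}
Let $\varepsilon_0\in(0,1)$ be a small constant, to be fixed in a moment. We define $\rho$ as the smallest number in $[r,\infty)$ such that
\begin{equation}\label{flat}
|u(x_0)-u(\xi)|\le\varepsilon_0\,\frac mr\,\max\{|\xi-x_0|,\rho\}\qquad\mbox{for all }\xi\in\overline{B_{1/4}(x_0)}.
\end{equation}
Taking $\xi=y_0$ shows that $\rho>r$. Since $|u|\le1$, we have $\rho\le2r/(\varepsilon_0m)\le2/(\varepsilon_0L)$. Thus $\rho/d\le2\varepsilon_0^{-1}L^{-3/4}$, and $\rho$ is admissible in \eqref{basic} for $\Lambda$ large. Set
\[
\mathcal I=\int_{B_{1/4}(x_0)}\frac{(m+|u(x_0)-u(\xi)|)^{p-2}}{\max\{|\xi-x_0|,\rho\}^{N+sp}}\,d\xi .
\]
We apply Lemma \ref{lm:two} with $\ell=\rho$ and $\theta=1$. We estimate its last integral by \eqref{flat} inside $B_{1/4}(x_0)$, and by $|u|\le1$ outside. This gives
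\[
b_\rho(x_0)-b_\rho(y_0)\ge(c-C\varepsilon_0)\,m\,\mathcal I-Cr .
\]
We fix $\varepsilon_0$ so that $C\varepsilon_0\le c/2$.

By the minimality of $\rho$, there is $\xi_0\in\overline{B_\rho(x_0)}$ with $|u(x_0)-u(\xi_0)|=\varepsilon_0m\rho/r$. By \eqref{max2},
\[
C_1m+|u(x_0)-u(\xi)|\ge\frac{\varepsilon_0}2\,\frac{m\rho}r\qquad\mbox{for }|\xi-\xi_0|\le\frac{\varepsilon_0\rho}{2C_1}.
\]
It follows that
\[
m\,\mathcal I\ge c\,m\Big(\frac{m\rho}r\Big)^{p-2}\rho^{-sp}=c\,G',\qquad\mbox{where }G':=G\Big(\frac\rho r\Big)^{-\sigma}\ge G .
\]
The last term of \eqref{basic} is at most $CG'\rho/d$. Using also \eqref{sizes} and \eqref{time}, we conclude from \eqref{basic} that
\[
G'\le C\,G'\big(L^{-(p-2)/2}+L^{-\gamma_0}+L^{-3/4}\big).
\]
This is impossible for $L\ge\Lambda$ large.
\end{proof}

\section{Regularity in time}\label{sec:time}

\begin{prop}\label{prop:time}
Let $u$ be a normalized solution. Then $\|\partial_tu\|_{L^\infty(Q_1)}\le C$.
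\end{prop}

If $sp<p-1$, then $\alpha(p-1)>sp$. By Proposition \ref{prop:space}, the integral defining $\A_ku$ converges absolutely and is bounded in $Q_1$. The claim then follows from \eqref{loc} and \eqref{f1}.

\emph{In the rest of this section we assume $sp\ge p-1$.} Then $\alpha=1$, so $u(\cdot,t)$ is Lipschitz in $B_{10}$ for $t\in(-10,0]$, with a constant $C_0=C_0(N,s,p)\ge1$. By \eqref{f1}, the same holds for $f(\cdot,t)$, for a.e. $t$ and with a constant $C$. We will repeatedly use that $\int|z|^pk(z)\,dz<\infty$.

\subsection{Energy estimates}

\begin{lm}\label{lm:L2}
We have $\|\partial_tu\|_{L^2(Q_6)}\le C$.
\end{lm}
\begin{proof}
We use the classical exponential mollification in time. For $h>0$, let $u^h$ be the solution of $h\,\partial_tu^h=u-u^h$ with $u^h(\cdot,-6)=u(\cdot,-6)$. Set $w=\partial_tu^h$, and let $\eta\in C_0^\infty(B_7)$ satisfy $0\le\eta\le1$ and $\eta=1$ in $B_6$.

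We test \eqref{loc} with $\eta^2w=\eta^2(u-u^h)/h$. By the chain rule in \cite[Chapter III, Proposition 1.2]{Sh},
\[
\int_{-6}^0\langle\partial_tu,\eta^2w\rangle\,dt=\int_{-6}^0\!\int\eta^2w^2\,dx\,dt+\frac1{2h}\int\eta^2(u-u^h)^2(x,0)\,dx\ge\int_{-6}^0\!\int\eta^2w^2\,dx\,dt .
\]
Next, with $\hat\eta(x,z)=\min\{\eta(x),\eta(x+z)\}$, we have
\[
\big|\delta_z(\eta^2w)-\hat\eta^2\,\delta_zw\big|\le C|z|\big(|\eta w|(x)+|\eta w|(x+z)\big).
\]
Since $h\,\delta_zw=\delta_zu-\delta_zu^h$, the monotonicity of $J_p$ gives
\[
J_p(\delta_zu)\,\delta_zw\ge J_p(\delta_zu^h)\,\delta_zw=\frac1p\,\partial_t|\delta_zu^h|^p .
\]
Therefore
\[
\int_{-6}^0\langle\A_ku,\eta^2w\rangle\,dt\ge-\frac1{2p}\iint\hat\eta^2\,|\delta_zu(x,-6)|^p\,k\,dz\,dx-C\int_{-6}^0\!\int\eta|w|\,dx\,dt .
\]
The first integral on the right is bounded by $C$, and so is $|f|$. Hence $\iint\eta^2w^2\le C+C\iint\eta|w|$, so that $\iint\eta^2w^2\le C$. We conclude by letting $h\to0$.
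\end{proof}

Since $f$ may be discontinuous in time, we work with
\[
v=\partial_tu-f\in L^2(Q_6).
\]
For a.e. $t\in(-6,0)$, it satisfies
\begin{equation}\label{ell}
\int v(x,t)\,\varphi(x)\,dx=-\langle\A_ku(\cdot,t),\varphi\rangle\qquad\mbox{for all Lipschitz $\varphi$ with compact support in $B_6$.}
\end{equation}
For $0<h<1$, let $v_h$ and $f_h$ be the averages of $v$ and $f$ over $(t-h,t)$. Then
\[
v_h(\cdot,t)=\frac{u(\cdot,t)-u(\cdot,t-h)}h-f_h(\cdot,t)
\]
is Lipschitz in space, and $v_h\to v$ in $L^2(Q_5)$ as $h\to0$. We also set
\[
\E_t(\varphi)=\iint|\delta_zu(x,t)|^{p-2}\,|\delta_z\varphi(x)|^2\,k(z)\,dz\,dx .
\]

\begin{lm}[Caccioppoli inequality]\label{lm:cacc}
Let $1\le R'<R\le2$, $d=R-R'$, $\lambda\ge0$ and $g=(v_h-\lambda)_+$. Let $0\le\eta\le1$ be a cut-off function which equals $1$ in $Q_{R'}$, vanishes for $|x|\ge R-d/2$ and for $t\le-R$, and satisfies $|\nabla\eta|+|\partial_t\eta|\le4/d$. Then
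\[
\sup_{-R<t\le0}\int\eta^2g^2\,dx+\int_{-R}^0\E_t(\eta g)\,dt\le\frac C{d^{N+2}}\iint_{Q_R}\big(g^2+1_{\{g>0\}}\big)\,dx\,dt .
\]
\end{lm}
\begin{proof}
At first we allow $R\le4$. Define
\[
a=(p-1)\int_0^1\big|\tau\,\delta_zu(x,t)+(1-\tau)\,\delta_zu(x,t-h)\big|^{p-2}d\tau,\qquad\mathcal B(\varphi,\psi)=\frac12\iint a\,\delta_z\varphi\,\delta_z\psi\,k\,dz\,dx .
\]
By \eqref{J}, we have $c\,|\delta_zu(x,t)|^{p-2}\le a\le C|z|^{p-2}$. Subtracting \eqref{ell} at the times $t$ and $t-h$, we find
\[
\int\partial_tv_h\,\varphi\,dx+\mathcal B(v_h,\varphi)=-\mathcal B(f_h,\varphi).
\]
We choose $\varphi=\eta^2g$ and use
\[
\delta_zv_h\,\delta_z(\eta^2g)\ge\delta_zg\,\delta_z(\eta^2g)=|\delta_z(\eta g)|^2-g(x)\,g(x+z)\,|\delta_z\eta|^2 .
\]
For the right-hand side, we write $\delta_z(\eta^2g)=\eta(x+z)\,\delta_z(\eta g)+(\eta g)(x)\,\delta_z\eta$. We have $|\delta_zf_h|\le C|z|$, and $\delta_z(\eta g)$ vanishes unless $x$ or $x+z$ belongs to $\{\eta g>0\}$. Young's inequality then gives
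\[
|\mathcal B(f_h,\eta^2g)|\le\frac12\mathcal B(\eta g,\eta g)+C\,|\{\eta g>0\}|+\frac Cd\int\eta g\,dx .
\]
We integrate in time and use $g\le g^2+1_{\{g>0\}}$. The left-hand side of the claimed inequality is thus at most
\begin{equation}\label{cacc0}
\frac Cd\iint_{Q_R}\big(g^2+1_{\{g>0\}}\big)\,dx\,dt+C\int_{-R}^0\iint g(x)\,g(x+z)\,|\delta_z\eta|^2\,|z|^{p-2}k\,dz\,dx\,dt .
\end{equation}
The last term is bounded by $Cd^{-2}\iint_{Q_{R+1}}g^2$. We apply this to $u$ and $-u$, with $R=4$, $R'=3$ and $\lambda=0$. By Lemma \ref{lm:L2}, we get
\[
\sup_{-3<t\le0}\int_{B_3}v_h^2\,dx\le C .
\]

Now let $R\le2$, and consider again the last term of \eqref{cacc0}. The pairs with $x,x+z\in B_R$ contribute at most $Cd^{-2}\iint_{Q_R}g^2$. For the other pairs with $\delta_z\eta\neq0$, one point lies in $B_{R-d/2}$ and the other in $B_3\setminus B_R$. Then $|z|^{p-2}k(z)\le Cd^{-N-2}$, so these pairs contribute at most
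\[
\frac C{d^{N+2}}\int_{-R}^0\Big(\int_{B_R}g\,dx\Big)\Big(\int_{B_3}|v_h|\,dx\Big)dt\le\frac C{d^{N+2}}\iint_{Q_R}g\,dx\,dt .
\]
This concludes the proof.
\end{proof}

\subsection{A Faber--Krahn type inequality}
The next lemma replaces the Sobolev inequality in the De Giorgi iteration.

\begin{lm}\label{lm:FK}
There exists $q=q(N,s,p)>0$ with the following property. Fix a time $t$ at which $v(\cdot,t)\in L^2(B_6)$ and \eqref{ell} holds. Let $R\le2$, $0<\varrho\le1/8$ and $\lambda\in\R$, and set
\[
\mu=\int_{B_{R+2\varrho}}(v-\lambda)_+\,dx .
\]
Then, for every Lipschitz function $\varphi\ge0$ with compact support in $B_R$,
\[
\int(v-\lambda)\,\varphi^2\,dx\le C\varrho\Big(\E_t(\varphi)+\int\varphi^2\,dx\Big)+C\varrho^{-q}\big(\mu+|\{\varphi>0\}|\big)\int\varphi^2\,dx .
\]
\end{lm}
\begin{proof}
We set
\[
\ell=\varrho^{2/(p-sp)},\qquad\tau=\varrho\,\ell^{sp},\qquad V(x)=\int|\delta_zu(x)|^{p-2}k_\ell(z)\,dz .
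\]
Since $p-sp\le1$, we have $\ell\le\varrho$ and $\tau\le\varrho$. The core of the proof is the pointwise estimate
\begin{equation}\label{point}
-b_\ell(x)\le\lambda+C\varrho\,\big(V(x)+1\big)+C\tau^{-2N}\mu\qquad\mbox{for every }x\in B_R .
\end{equation}
To prove it, fix $x\in B_R$ and let $P(\xi)=C_0|\xi-x|^2/\varrho$. Let $y$ be a minimum point of $u+P$ in $\overline{B_1(x)}$, and put $r=|x-y|$ and $m=u(x)-u(y)$. Then $C_0r^2/\varrho\le m\le C_0r$, so that
\begin{equation}\label{rm}
r\le\varrho,\qquad m\ge r^2/\varrho .
\end{equation}

\step{Step 1: Estimate at the point $y$.}
In $B_1(x)$, define
\[
\phi(\xi)=u(y)+P(y)+\tau^2-P(\xi)-|\xi-y|^2,\qquad\psi=(\phi-u)_+ ,
\]
and extend $\psi$ by zero. By the minimality of $y$, we have $\psi\le\psi(y)=\tau^2$, and $\psi$ is supported in $\overline{B_\tau(y)}\subset B_{R+2\varrho}$. In $B_{3\varrho}(x)$ we have $|\nabla\phi|\le C$ and $|D^2\phi|\le C/\varrho$. In particular $\psi$ is $C$-Lipschitz, and hence $\int\psi\ge c\,\tau^{2N+2}$. By \eqref{Tmon} and \eqref{smooth},
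\[
\langle\A_{k-k_\ell}u,\psi\rangle\le\langle\A_{k-k_\ell}\phi,\psi\rangle\le C\,\frac{\ell^{\,p-sp}}\varrho\int\psi=C\varrho\int\psi .
\]
We now use \eqref{ell} and obtain
\[
-\int b_\ell\,\psi=\int v\,\psi+\langle\A_{k-k_\ell}u,\psi\rangle\le(\lambda+C\varrho)\int\psi+\tau^2\mu .
\]
The function $b_\ell$ is Lipschitz with constant $C\int k_\ell\le C\ell^{-sp}$. It therefore oscillates by at most $C\varrho$ on the support of $\psi$. Dividing by $\int\psi$, we get
\begin{equation}\label{aty}
-b_\ell(y)\le\lambda+C\varrho+C\tau^{-2N}\mu .
\end{equation}

\step{Step 2: From $y$ to $x$.}
We claim that
\begin{equation}\label{ytox}
b_\ell(x)-b_\ell(y)\ge-C\varrho\,\big(V(x)+1\big).
\end{equation}
Let $\theta\in(0,1)$ be a constant to be chosen, and let $\ell'=\max\{\ell,\theta r\}\le\varrho$. We apply Lemma \ref{lm:two} with $\ell'$ in place of $\ell$. We have $|\delta_zu|^{p-1}\le C_0|z|\,|\delta_zu|^{p-2}$ and $\max\{|z|,\ell'\}^{-N-sp}\le k_\ell(z)+1$, and therefore
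\begin{equation}\label{farpart}
b_{\ell'}(x)-b_{\ell'}(y)\ge c\,m^{p-1}(\ell')^{-sp}-C_\theta\,\varrho\,\big(V(x)+1\big),
\end{equation}
with $c$ independent of $\theta$. If $\ell'=\ell$, this gives \eqref{ytox}.

Otherwise $\ell'=\theta r$, and we must estimate $b_\ell-b_{\ell'}=\A_{k_\ell-k_{\ell'}}u$ at both points. At $x$, the Lipschitz bound gives
\[
|b_\ell(x)-b_{\ell'}(x)|\le C_0\,\ell'\,V(x)\le C\varrho\,V(x).
\]
At $y$, minimality gives $u(y)-u(y+z)\le P(y+z)-P(y)$. By \eqref{smooth} and \eqref{rm},
\[
b_\ell(y)-b_{\ell'}(y)\le-\A_{k_\ell-k_{\ell'}}P(y)\le C\Big(\frac r\varrho\Big)^{p-2}\frac{(\theta r)^{p-sp}}\varrho\le C\,\theta^{p}\,m^{p-1}(\ell')^{-sp},
\]
with $C$ independent of $\theta$. For $\theta=\theta(N,s,p)$ small, this is absorbed by the positive term in \eqref{farpart}. Thus \eqref{ytox} holds, and \eqref{point} follows from \eqref{aty}.

\step{Step 3: Conclusion.}
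By \eqref{ell},
\[
\int(v-\lambda)\varphi^2=\int(-b_\ell-\lambda)\varphi^2-\langle\A_{k-k_\ell}u,\varphi^2\rangle .
\]
For the last term, the Cauchy--Schwarz inequality gives
\[
|\langle\A_{k-k_\ell}u,\varphi^2\rangle|\le C\,\E_t(\varphi)^{\frac12}\Big(\int\varphi^2dx\int_{B_\ell}|z|^pk\,dz\Big)^{\frac12}\le C\varrho\Big(\E_t(\varphi)+\int\varphi^2\Big).
\]
For the other term we use \eqref{point}. Distinguishing the cases $\varphi(x+z)=0$ and $\varphi(x+z)>0$, we have
\[
\int V\varphi^2\,dx\le\E_t(\varphi)+C\ell^{-N-sp}\,|\{\varphi>0\}|\int\varphi^2\,dx .
\]
Since $\ell$ and $\tau$ are fixed powers of $\varrho$, the lemma follows.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{prop:time} for $sp\ge p-1$]
For $\Lambda\ge1$ and $j\ge0$, define
\[
\lambda_j=\Lambda(2-2^{-j}),\qquad R_j=1+2^{-j},\qquad Y_j=\Lambda^{-2}\iint_{Q_{R_j}}(v-\lambda_j)_+^2\,dx\,dt .
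\]
Let $Y_{j,h}$ be the same quantity with $v_h$ in place of $v$, so that $Y_{j,h}\to Y_j$ as $h\to0$. If $\lambda\ge\lambda_{j+1}$ and $g=(v_h-\lambda)_+$, then
\[
g^2+1_{\{g>0\}}\le(1+4^{j+1})(v_h-\lambda_j)_+^2 .
\]
Lemma \ref{lm:cacc} with $(R,R',\lambda)=(R_j,R_{j+1},\lambda_{j+1})$ therefore gives
\[
\int_{B_{R_{j+1}}}(v_h-\lambda_{j+1})_+^2\,dx\le C^{j+1}\Lambda^2Y_{j,h}\qquad\mbox{for }-R_{j+1}<t\le0 .
\]
Letting $h\to0$, the same holds for $v$ and $Y_j$, for a.e. $t$. By Chebyshev's inequality, for these $t$,
\begin{equation}\label{small}
\int_{B_{R_{j+1}}}(v-\lambda_{j+2})_+\,dx\le C^{j+1}\Lambda Y_j,\qquad\big|\{v_h>\lambda_{j+3}\}\cap B_{R_{j+1}}\big|\le C^{j+1}Y_{j,h}.
\end{equation}

Next, let $\eta$ be a cut-off as in Lemma \ref{lm:cacc}, for $(R,R')=(R_{j+2},R_{j+3})$. For $T>0$, set
\[
\varphi=\min\{\eta\,(v_h-\lambda_{j+3})_+,\,T\}.
\]
Truncation does not increase $\E_t$, so that lemma yields
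\[
\int\E_t(\varphi)\,dt+\iint\varphi^2\,dx\,dt\le C^{j+1}\Lambda^2Y_{j,h}.
\]
Let $0<\varrho\le2^{-j-3}$, so that $R_{j+2}+2\varrho\le R_{j+1}$. We apply Lemma \ref{lm:FK} with $R=R_{j+2}$ and $\lambda=\lambda_{j+2}$ at a.e. time. We then integrate in time and use \eqref{small}, to get
\[
\iint(v-\lambda_{j+2})\,\varphi^2\,dx\,dt\le C^{j+1}\Lambda^2\,Y_{j,h}\Big(\varrho+\varrho^{-q}\big(\Lambda Y_j+Y_{j,h}\big)\Big).
\]
We first let $h\to0$ along a sequence, by dominated convergence, and then $T\to\infty$, by monotone convergence. The left-hand side tends to
\[
\iint(v-\lambda_{j+2})\,\eta^2(v-\lambda_{j+3})_+^2\,dx\,dt\ge2^{-j-3}\Lambda^3\,Y_{j+3}.
\]
Since $\Lambda\ge1$, we arrive at
\[
Y_{j+3}\le C^{j+1}\big(\varrho\,Y_j+\varrho^{-q}\,Y_j^2\big),
\]
with $C$ independent of $\Lambda$. Up to enlarging $C$, this also holds for $\varrho>2^{-j-3}$, because $Y_{j+3}\le Y_j$. The choice $\varrho=Y_j^{1/(q+1)}$ gives
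\[
Y_{j+3}\le C^{j+1}\,Y_j^{1+\frac1{q+1}},
\]
which is trivially true when $Y_j=0$.

By the lemma on fast geometric convergence \cite[Chapter I, Lemma 4.1]{DiB}, $Y_{3j}\to0$ provided that $Y_0$ is smaller than a constant depending on $N,s,p$. By Lemma \ref{lm:L2} we have $Y_0\le C\Lambda^{-2}$, so this is the case for some $\Lambda=\Lambda(N,s,p)$. Hence $v\le2\Lambda$ a.e. in $Q_1$. The same argument applies to $-u$. Since $\partial_tu=v+f$ and $f$ is bounded, the proof is complete.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\varepsilon=\varepsilon(s,p)>0$ such that $16\varepsilon\le1/4$ and $16\varepsilon^{sp}\le1/2$. For $(x_*,t_*)\in Q_{R/4,R^{sp}/4}(x_0,T_0)$ and $A\ge1$, consider
\[
\tilde u(x,t)=\frac1{A\mathcal M}\,u\Big(x_*+\varepsilon Rx,\ t_*+(A\mathcal M)^{2-p}(\varepsilon R)^{sp}\,t\Big).
\]
Since $A\mathcal M\ge1$, this change of variables maps $Q_{16}$ into $Q_{R,R^{sp}}(x_0,T_0)$. By Remark \ref{oss:scaling}, $\tilde u$ is a solution in $Q_{16}$, and $|\tilde u|\le1$ there. Splitting $\R^N$ into $B_R(x_0)$ and its complement, we see that $\|\tilde u(\cdot,t)\|_{L^{p-1}_{sp}}\le C/A$. Thus $\tilde u$ is a normalized solution for a suitable $A=A(N,s,p)$.

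Proposition \ref{prop:space} now gives
\[
|u(x_*,t_*)-u(y,t_*)|\le C\mathcal M\Big(\frac{|x_*-y|}R\Big)^\alpha\qquad\mbox{for }|x_*-y|\le\varepsilon R .
\]
For the remaining $y\in B_R(x_0)$, the same bound follows from $|u|\le\mathcal M$. Proposition \ref{prop:time} gives $|\partial_tu|\le C\mathcal M^{p-1}R^{-sp}$ a.e. in a backward cylinder of fixed size with vertex $(x_*,t_*)$. Since this point is arbitrary and $u$ is continuous, we obtain \eqref{mainest}.
\end{proof}

\section{Optimality of the spatial exponent}\label{sec:ex}

We recall some facts on the Cauchy problem for $p>2$, for which we refer to \cite{MRT,Va}. Equation \eqref{PDE} is the gradient flow in $L^2(\R^N)$ of the convex functional $\frac1p[u]^p_{W^{s,p}(\R^N)}$. For every $u_0\in L^2(\R^N)$ it has a unique strong solution $S_tu_0\in C([0,\infty);L^2(\R^N))$, which is a local weak solution for $t>0$. Moreover,
\begin{equation}\label{contr}
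\|S_tu_0-S_tv_0\|_{L^\infty(\R^N)}\le\|u_0-v_0\|_{L^\infty(\R^N)}.
\end{equation}
We also fix a smooth radial function $0\le\chi\le1$, equal to $0$ in $B_2$ and to $1$ outside $B_3$. We set
\begin{equation}\label{Kd}
K^d(z)=K(z)\,\chi(z/d),\qquad d>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Recall that here $\alpha(p-2)=sp$. In particular, $\alpha(p-1)-sp=\alpha$ and $2(p-2)>sp$.

\step{Step 1: The solution.}
Let
\[
u_0(x)=(1-\chi(x))\,|x|^2\sin\big(|x|^{1-2/\alpha}\big),\qquad u_0(0)=0 .
\]
We have $|u_0|\le|x|^2$ and $|\nabla u_0|\le C|x|^{2-2/\alpha}$. For $|y|\le|x|\le1$, we use the first bound if $|x-y|\ge|x|^{2/\alpha}/2$ and the second one otherwise. This shows that $u_0\in C^{0,\alpha}(\R^N)$.

Let $u(\cdot,t)=S_tu_0$. By uniqueness, $u$ is even in $x$. By \eqref{contr} and translation invariance, $|u|\le C$ and $[u(\cdot,t)]_{C^{0,\alpha}}\le C$ for all $t\ge0$. Hence $u$ is continuous. Since $\alpha(p-1)>sp$, the integral $\A_Ku$ converges absolutely and defines a bounded continuous function. Thus $\partial_tu=-\A_Ku$ holds at every point.

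For $0<\varepsilon<1$, we define
\[
w(x,t)=u(x,t)-u(0,t),\qquad M(t)=1+\sup_{x\in\R^N}\frac{|w(x,t)|}{\max\{|x|,\varepsilon\}^2}.
\]
The function $M$ is finite and continuous, and $M(0)\le2$.

\step{Step 2: An estimate for $\partial_tw$.}
We claim that
\begin{equation}\label{ode}
|\partial_tw(x,t)|\le C\,M(t)^{p-1}d^2,\qquad d=\max\{|x|,\varepsilon\},
\end{equation}
with $C$ independent of $\varepsilon$. Since $\partial_tw$ is bounded, we may assume $d\le1$. We split $K=(K-K^d)+K^d$.

For $|x'|\le d$ and $|z|\le3d$, we have $|\delta_zu(x')|\le C\min\{|z|^\alpha,Md^2\}$. Splitting the integral at $|z|=d^{2/\alpha}$, we get
\[
|\A_{K-K^d}u(x')|\le C\,(d^{2/\alpha})^{\alpha(p-1)-sp}+C\,(Md^2)^{p-1}(d^{2/\alpha})^{-sp}\le CM^{p-1}d^2 .
\]
We use this for $x'=x$ and $x'=0$. For the other part, the evenness of $w$ and $K^d$ gives
\[
\begin{split}
\A_{K^d}u(x)-\A_{K^d}u(0)&=\int\big[J_p(w(x)-w(\xi))-J_p(-w(\xi))\big]K^d(\xi-x)\,d\xi\\
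&\quad-\int J_p(w(\xi))\Big[\frac{K^d(\xi-x)+K^d(\xi+x)}2-K^d(\xi)\Big]d\xi .
\end{split}
\]
Both integrands vanish for $|\xi|<d$. For $|\xi|\ge d$, we have $|w(x)|\le Md^2$ and $|w(x)|+|w(\xi)|\le CM\min\{|\xi|,1\}^2$. Moreover, the second difference of $K^d$ is at most $Cd^2|\xi|^{-N-sp-2}$. By \eqref{J}, both integrals are bounded by
\[
CM^{p-1}d^2\int_{\R^N}\frac{\min\{|\xi|,1\}^{2(p-2)}}{|\xi|^{N+sp}}\,d\xi\le CM^{p-1}d^2 ,
\]
where we used $2(p-2)>sp$. This proves \eqref{ode}.

\step{Step 3: Conclusion.}
Integrating \eqref{ode}, we find $M(t)\le2+C\int_0^tM^{p-1}\,d\tau$. Hence $M\le3$ on an interval $[0,T]$ which does not depend on $\varepsilon$. We integrate \eqref{ode} once more and let $\varepsilon\to0$. After decreasing $T$ if necessary, we obtain
\[
|w(x,t)-u_0(x)|\le Ct\,|x|^2\le\tfrac12|x|^2\qquad\mbox{for }0\le t\le T .
\]
In particular, $|w(x,t)|\le2|x|^2$. Now let
\[
x_j=\Big(\frac\pi2+j\pi\Big)^{-\frac\alpha{2-\alpha}}\mathbf e_1,\qquad j\ge1 .
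\]
Then $u_0(x_j)=(-1)^j|x_j|^2$ and $|x_j-x_{j+1}|\le C|x_j|^{2/\alpha}$. Consequently,
\[
|u(x_j,t)-u(x_{j+1},t)|\ge\tfrac12|x_j|^2\ge c\,|x_j-x_{j+1}|^\alpha\qquad\mbox{for all }j\ge1\mbox{ and }0\le t\le T .
\]
When $\alpha=1$, this is incompatible with $u(\cdot,t)$ being $C^1$ near the origin, since $\nabla u(0,t)=0$.
\end{proof}

\appendix
\section{Stationary solutions}\label{sec:stat}

\begin{proof}[Proof of Proposition \ref{prop:stat}]
Weak solutions are locally bounded by \cite{DKP}. After a translation and a scaling, we may therefore regard $u$ as a time-independent normalized solution. By Proposition \ref{prop:space}, $u\in C^{0,\alpha}(B_{10})$, and so $\A_Ku=0$ holds pointwise in $B_3$. We may assume that $u$ is not a.e. constant in $\R^N$. In this proof the constants may depend on $u$.

With $K^\ell$ as in \eqref{Kd}, the equation reads
\begin{equation}\label{HF}
H_\ell(x,u(x))+F_\ell(x)=0,\qquad H_\ell(x,a)=\int J_p(a-u(\xi))\,K^\ell(\xi-x)\,d\xi,\quad F_\ell=\A_{K-K^\ell}u .
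\end{equation}
The function $a\mapsto\int|a-u(\xi)|^{p-2}(1+|\xi|)^{-N-sp}d\xi$ is continuous and positive. Hence there are $c_0,\ell_0>0$ such that, for $\ell\le\ell_0$, $|x|\le2$ and $|a|\le1$,
\[
\partial_aH_\ell\ge c_0,\qquad|\nabla_xH_\ell|\le C\ell^{-sp-1}.
\]
On the same set, the first derivatives of $H_\ell$ are H\"older continuous with exponent $\vartheta=\min\{1,p-2\}$ and norm at most $C\ell^{-sp-2}$.

\step{Step 1: Lipschitz continuity.}
Fix $|h|\le1$ and maximize $(1-|x|^2)^{sp+1}(u(x)-u(x-h))$ over $\overline{B_1}$. Suppose that the maximum is positive and is attained at $x$. Put $d=1-|x|^2$, $m=u(x)-u(x-h)$ and $\ell=\varepsilon_1d$, where $\varepsilon_1\le\min\{\ell_0,1/12\}$. For $|z|\le3\ell$, maximality gives
\[
u(x+z)-u(x+z-h)\le m\Big(1+C\frac{|z|}d\Big).
\]
By \eqref{J} and the identity $\alpha(p-2)=sp$,
\[
F_\ell(x)-F_\ell(x-h)\ge-C\,\frac md\int_{B_{3\ell}}|z|^{\alpha(p-2)+1}K(z)\,dz\ge-C\varepsilon_1m .
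\]
Subtracting \eqref{HF} at $x$ and at $x-h$, we get
\[
(c_0-C\varepsilon_1)\,m\le C\,\ell^{-sp-1}|h| .
\]
For $\varepsilon_1$ small, this gives $d^{sp+1}m\le C|h|$. Thus $u$ is locally Lipschitz in $B_1$.

\step{Step 2: H\"older continuity of the gradient.}
By Step 1 and \eqref{J}, for $\ell$ small the function $F_\ell$ is Lipschitz in $B_{1/2}$, with constant
\[
C\int_{B_{3\ell}}|z|^{p-2}K(z)\,dz=C\ell^{\,p-2-sp}.
\]
Differentiating \eqref{HF} at a.e. point of $B_{1/2}$, we find
\[
|\nabla u-G_\ell|\le C\ell^{\,p-2-sp},\qquad\mbox{where }G_\ell(x)=-\frac{\nabla_xH_\ell}{\partial_aH_\ell}(x,u(x)).
\]
Moreover, $[G_\ell]_{C^{0,\vartheta}(B_{1/2})}\le C\ell^{-2sp-3}$. Hence, for a.e. $x,y\in B_{1/2}$,
\[
|\nabla u(x)-\nabla u(y)|\le C\ell^{\,p-2-sp}+C\ell^{-2sp-3}|x-y|^\vartheta .
\]
Since $p-2-sp>0$, we conclude by choosing $\ell$ equal to a suitable power of $|x-y|$.
\end{proof}

\end{document}
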